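\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathcal{F}}
\newcommand{\pel}{\mathbf{P}}
\newcommand{\vs}{\mathcal{R}}
\newcommand{\an}{\mathbf{\Sigma}^1_1}
\newcommand{\cls}[1]{\langle #1\rangle^{\vs}_{\cong}}
\newcommand{\da}[2]{\langle #1,#2\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\res}[1]{\mathord{\upharpoonright}_{#1}}
\newcommand{\comp}{\overset{c}{\hookrightarrow}}
\DeclareMathOperator{\Lip}{Lip}
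\DeclareMathOperator{\conv}{conv}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\begin{document}

\title[Isomorphism of Lipschitz-free spaces]{Isomorphism of Lipschitz-free spaces is a complete analytic equivalence relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every analytic equivalence relation on the Cantor space reduces continuously to linear isomorphism of separable Lipschitz-free spaces, and that any one prescribed equivalence class can be sent to the class of Pe{\l}czy\'nski's universal basis space. The proof also shows that the spaces $\F(\ell_p)$, $1<p<\infty$, are pairwise non-isomorphic.
\end{abstract}

\maketitle

\section{Introduction}

Given a metric space $M$ with base point $0$, write $\Lip_0(M)$ for the Banach space of Lipschitz functions $f:M\to\R$ with $f(0)=0$, normed by the Lipschitz constant $\Lip(f)$. The point evaluations $\delta(x)$, $x\in M$, generate a closed subspace $\F(M)$ of $\Lip_0(M)^*$, called the Lipschitz-free space, or free space, over $M$. Our general references are \cite{GK,We}.

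Free spaces are hard to tell apart. For instance, Pe{\l}czy\'nski's universal basis space $\pel$ \cite{Pe69} is isomorphic both to $\F(\pel)$ \cite{GK} and to the free space over a compact convex set \cite{GP}. Ordinal indices yield uncountable families of pairwise non-isomorphic separable free spaces \cite{Ba,BLP,HLP}. For free spaces over infinite-dimensional separable Banach spaces, the main invariants have been approximation properties \cite{GK} and weak sequential completeness, which $\F(X)$ is known to have when $X$ is superreflexive \cite{ANPP,KP}. Recently, Mason \cite{Ma} proved that $\F(\R^n)$ has the Dunford--Pettis property, and so separated it from $\F(\ell_p)$, $1<p<\infty$.

Smith \cite{Sm1,Sm2} studied the classification problem using descriptive set theory, and we adopt his framework. Let $\vs$ be Vershik's Polish space of metrics on $\omega$, with the topology of pointwise convergence. For $d\in\vs$, let $M_d$ be the completion of $(\omega,d)$. Writing $\cong$ for linear isomorphism, put
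\[
 d\approx d'\iff \F(M_d)\cong\F(M_{d'}),\qquad \cls{X}=\{d\in\vs:\F(M_d)\cong X\}.
\]
Both $\approx$ and its classes are analytic ($\an$), by \cite[Proposition 3.1]{Sm1}. The main theorem of \cite{Sm2} states that $\cls{\pel}$ is a $\an$-complete set. That paper asks whether $E_0$, the relation of eventual equality on $2^\omega$, is Borel reducible to $\approx$, and whether $\approx$ has continuum many classes \cite[Problems 3.8 and 3.9]{Sm2}.

We determine the complexity of the whole relation. An analytic equivalence relation is \emph{complete} if every analytic equivalence relation on a Polish space is Borel reducible to it. Ferenczi, Louveau and Rosendal \cite{FLR} proved that isomorphism of separable Banach spaces is complete. Our main result contains both their theorem and Smith's.

\begin{theorem}\label{th:main}
Let $E$ be an analytic equivalence relation on $2^\omega$, and let $A$ be either an $E$-class or the empty set. There is a continuous map $y\mapsto d_y$ from $2^\omega$ to $\vs$ such that each $M_{d_y}$ is isometric to a Banach space $X_y$ with a monotone basis and, for all $y,z\in2^\omega$,
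\begin{enumerate}
\item $y\mathrel{E}z\iff X_y\cong X_z\iff\F(X_y)\cong\F(X_z)$;
\item $y\in A\iff\F(X_y)\cong\pel$;
\item $X_y$ is reflexive if $y\notin A$.
\end{enumerate}
In particular, $\approx$ is a complete analytic equivalence relation.
\end{theorem}

Smith's theorem is the case in which $A$ is a $\an$-complete set and all other $E$-classes are singletons. The case $E=E_0$ answers both questions above positively. Taking $A=\varnothing$ shows that free spaces over reflexive spaces with a basis are already as hard to classify as arbitrary separable Banach spaces. The construction also shows that Smith's theorem holds within the compact metric spaces.

\begin{corollary}\label{co:compact}
The set $\{d\in\cls{\pel}: M_d\text{ is compact}\}$ is $\an$-complete.
\end{corollary}

To prove Theorem \ref{th:main}, we must recover linear information about $X$ from the isomorphism type of $\F(X)$. The next result allows this. Here $[f_n]$ denotes the closed linear span of $(f_n)$.

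\begin{theorem}\label{th:transfer}
Let $X$ be a reflexive Banach space with a basis.
\begin{enumerate}
\item The space $\F(X)$ is weakly sequentially complete.
\item Let $(f_n)$ be a bounded sequence in $\Lip_0(X)$ that tends to $0$ pointwise. Suppose that $\|Jf_n\|\to0$ for every bounded linear operator $J:[f_n]\to X^*$. Then $f_n\to0$ uniformly on every weakly compact subset of $\F(X)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{co:lp}
The free space over any reflexive Banach space is weakly sequentially complete. If $1<q<p<\infty$, then $\F(\ell_p)$ has no complemented copy of $\ell_q$, and hence $\F(\ell_p)\not\cong\F(\ell_q)$.
\end{corollary}

Let us describe the proofs and their sources. Theorem \ref{th:transfer} rests on an inequality that controls a weakly precompact subset of $\F(X)$ by the integral of the gradient against a single probability measure. We obtain it from the cut-off construction that Bourgain devised for spaces of smooth functions \cite{Bo83,Bo84}. His methods were applied to free spaces in \cite{KP} and \cite{Ma}, and Mason's argument in $\R^n$ is the closest to ours. We add a separation argument, which removes any dependence on the dimension, and a linear choice of gradients with respect to the resulting measure.

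For Theorem \ref{th:main} we follow the plan of \cite{FLR}. Equivalence classes are coded by the trees of Louveau and Rosendal \cite{LR}, a Banach space is built on each tree, and isomorphisms come from the decomposition method. We define an isomorphic invariant $\Lambda(Y)\subseteq2^\omega$ for which Theorem \ref{th:transfer} gives $\Lambda(\F(X))=\Lambda(X)$. We then realise every analytic set as $\Lambda(X)$ for a reflexive space $X$, by an interpolation in the style of \cite{DFJP}. The distinguished class $A$ is handled by Bossard's tree spaces \cite{Bos}.

Section \ref{se:prelim} collects the results that we quote. Theorem \ref{th:transfer} and Corollary \ref{co:lp} are proved in Section \ref{se:transfer}. Section \ref{se:main} contains the proofs of Theorem \ref{th:main} and Corollary \ref{co:compact}, and closes with some problems.

\begin{remark}
Theorem \ref{th:main} is not a formal consequence of \cite{FLR}, because non-isomorphic Banach spaces can have isomorphic free spaces \cite{DF}. The difficulty of distinguishing free spaces over Banach spaces is also the obstacle, described in \cite[Remark 1.2]{Sm2}, to using Bossard's spaces in this setting. Theorem \ref{th:transfer}\,(1) removes that obstacle.
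\end{remark}

\section{Notation and preliminaries}\label{se:prelim}

Banach spaces are real, and operators are bounded and linear. We write $X\comp Y$ if $X$ is isomorphic to a complemented subspace of $Y$, and $\ell_2(X)$ for the $\ell_2$-sum of countably many copies of $X$. By Pe{\l}czy\'nski's decomposition method, if $X\comp Y\comp X$ and $X\cong\ell_2(X)$, then $X\cong Y$. The space $\pel$ has a basis and satisfies $\pel\cong\ell_2(\pel)\cong\F(\pel)$, and $Y\comp\pel$ for every separable $Y$ with the bounded approximation property (BAP); see \cite{Pe69,Pe71} and \cite[p.~139]{GK}. Thus, for separable $Y$,
\begin{equation}\label{eq:pel}
Y\text{ has the BAP and }\pel\comp Y\quad\Longrightarrow\quad Y\cong\pel.
\end{equation}
A set is \emph{weakly precompact} if every sequence in it has a weakly Cauchy subsequence. We shall use Grothendieck's lemma \cite[Chapter XIII]{Di}: a set $W\subseteq Y$ is relatively weakly compact if, for each $\ep>0$, it is contained in $W_\ep+\ep B_Y$ for some weakly compact $W_\ep$.

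We identify $\F(M)^*$ with $\Lip_0(M)$, and $\F(K)$ with a subspace of $\F(M)$ when $0\in K\subseteq M$. If a Lipschitz function $g$ does not vanish at $0$, then $\da{g}{m}$ means $\da{g-g(0)}{m}$. A pointwise convergent sequence with bounded Lipschitz constants converges on each $m\in\F(M)$, and uniformly on compact subsets of $M$. Every Lipschitz map from $M$ to a Banach space that vanishes at $0$ extends to an operator on $\F(M)$. Each $m\in\F(M)$ with $\|m\|<1$ has an expansion
\begin{equation}\label{eq:molecules}
m=\sum_i a_i\frac{\delta(x_i)-\delta(y_i)}{d(x_i,y_i)},\qquad x_i\neq y_i,\quad\sum_i|a_i|\leq1.
\end{equation}

\begin{proposition}[{\cite[Theorem 3.1]{GK}, \cite[Theorem 4]{GO}}]\label{pr:lift}
Let $X$ be a separable Banach space and let $Q\subseteq X$ be a closed convex set that contains $0$ and has dense linear span. Then $X\comp\F(Q)$. In particular, $X\comp\F(X)$.
\end{proposition}

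\begin{proposition}[{\cite[Theorem 2.3]{ANPP}}]\label{pr:tight}
Let $M$ be complete, let $W\subseteq\F(M)$ be weakly precompact and let $\ep>0$. There are a compact set $K\subseteq M$ and a map $\tau:W\to\F(K)$ such that $\|m-\tau m\|\leq\ep$ for all $m\in W$, and $\tau$ is a uniform limit on $W$ of operators on $\F(M)$.
\end{proposition}

Such a uniform limit preserves weakly Cauchy sequences, so $\tau(W)$ is weakly precompact.

For descriptive set theory we refer to \cite{Ke}. A tree is a non-empty set of finite sequences closed under restriction. We write $|t|$ for the length of $t$, and $t\preccurlyeq t'$ if $t'$ extends $t$. A \emph{chain} is a set of pairwise comparable nodes, and a \emph{segment} is a set of the form $\{t:t_1\preccurlyeq t\preccurlyeq t_2\}$. Nodes of a tree $T$ on $2\times\omega$ are written as pairs $(u,s)\in2^{<\omega}\times\omega^{<\omega}$ with $|u|=|s|$. For $\alpha\in2^\omega$ and $u\in2^{<\omega}$, put
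\[
T^\alpha=\{(v,s)\in T:v\prec\alpha\},\qquad T[u]=\{(v,s)\in T:u\preccurlyeq v\}.
\]
The projection $p[T]$ is the set of $\alpha$ for which the subtree $T^\alpha$ is ill-founded. An \emph{embedding} between trees on $2\times\omega$ is an injection that preserves first coordinates and commutes with restriction. It is an order isomorphism onto a subtree.

\begin{proposition}[{\cite[Theorem 2.4]{LR}}]\label{pr:LR}
For every analytic equivalence relation $E$ on $2^\omega$ there is a tree $\Theta$ on $2\times2\times\omega$ such that
\begin{enumerate}
\item $y\mathrel{E}z$ if and only if there is $c\in\omega^\omega$ with $(y\res n,z\res n,c\res n)\in\Theta$ for all $n$;
\item if $(u,u',s),(u',u'',s')\in\Theta$, then $(u,u'',s+s')\in\Theta$, where addition is coordinatewise.
\end{enumerate}
\end{proposition}

We need the following consequence, which is also essentially in \cite{LR}.

\begin{lemma}\label{lm:trees}
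For every analytic equivalence relation $E$ on $2^\omega$ there are trees $T_y$ on $2\times\omega$, depending continuously on $y\in2^\omega$, such that $p[T_y]$ is the class $[y]_E$, and $T_y$ embeds into $T_z$ whenever $y\mathrel{E}z$.
\end{lemma}

\begin{proof}
Set $T_y=\{(u,s):(u,y\res{|u|},s)\in\Theta\}$. Whether a given node lies in $T_y$ depends on finitely many coordinates of $y$, and $p[T_y]=[y]_E$ by (1). If $c$ witnesses $y\mathrel{E}z$ in (1), then $(u,s)\mapsto(u,s+c\res{|s|})$ embeds $T_y$ into $T_z$, by (2).
\end{proof}

\section{The proof of Theorem \ref{th:transfer}}\label{se:transfer}

Let $C^1(X)$ be the algebra of continuously Fr\'echet differentiable real functions on a Banach space $X$. For compact $K\subseteq X$ and bounded $W\subseteq\F(X)$ we write
\[
\|g\|_K=\max_{x\in K}|g(x)|,\qquad\|Dg\|_K=\max_{x\in K}\|Dg(x)\|,\qquad|g|_W=\sup_{m\in W}|\da gm|.
\]
The first lemma is the main step. The products $\psi_kg_k$ in its proof are Bourgain's device.

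\begin{lemma}\label{lm:control}
Let $K$ be a compact convex subset of a Banach space $X$ with $0\in K$, let $W\subseteq\F(K)$ be weakly precompact and let $\ep>0$. There are a Borel probability measure $\nu$ on $K$ and a constant $C$ such that
\[
|g|_W\leq\ep\|Dg\|_K+C\Big(\int\|Dg\|\dd\nu+\|g\|_K\Big),\qquad g\in C^1(X).
\]
\end{lemma}

\begin{proof}
We may assume that $\ep<1$ and that $\|m\|<1$ for all $m\in W$. Expand $m\in W$ as in \eqref{eq:molecules}, with $x_i,y_i\in K$. Put $\sigma_m=\sum_i|a_i|\lambda_i$, where $\lambda_i$ is the uniform probability measure on $[x_i,y_i]\subseteq K$. Then $\sigma_m(K)\leq1$ and
\begin{equation}\label{eq:sigma}
|\da gm|\leq\int\|Dg\|\dd\sigma_m,\qquad g\in C^1(X).
\end{equation}

For $r>0$, let
\[
G_r=\{g\in C^1(X):\|Dg\|_K\leq1,\ \|g\|_K\leq r,\ |g|_W>\ep\}.
\]
It suffices to find $r$ and $\nu$ such that $\int\|Dg\|\dd\nu\geq2r$ for all $g\in G_r$. Indeed, if $g\in C^1(X)$ and $t$ exceeds each of $\|Dg\|_K$, $r^{-1}\|g\|_K$ and $r^{-1}\int\|Dg\|\dd\nu$, then $g/t\notin G_r$, which forces $|g|_W\leq\ep t$. So we can take $C=\ep/r$.

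Suppose that there are no such $r$ and $\nu$. Then each $G_r$ is non-empty. Moreover, the convex hull in $C(K)$ of the functions $\|Dg(\cdot)\|$, $g\in G_r$, meets the open convex set $O=\{h\in C(K):\max h<2r\}$. Otherwise a non-zero measure would separate the two sets. Being bounded above on $O$, it would be positive, and its normalisation would be a suitable $\nu$. As $G_r$ is symmetric, it follows that for each $r>0$ there is a finitely valued random pair $(g,m)\in G_r\times W$ such that
\begin{equation}\label{eq:pair}
\da gm>\ep\quad\text{always},\qquad\text{and}\qquad\E\|Dg(x)\|\leq2r\quad\text{for all }x\in K.
\end{equation}

Put $\eta_k=2^{-k-3}\ep$ for $k\geq1$. We recursively define independent, finitely valued random triples $(g_k,m_k,\phi_k)$ with $\phi_k\in C^1(X)$. Given those of index less than $k$, set
\[
\psi_k=\prod_{j<k}(1-\phi_j).
\]
Choose a number $r_k\in(0,\eta_k]$ such that $r_k\|D\psi_k\|_K\leq\eta_k$ for each of the finitely many values of $\psi_k$. Let $(g_k,m_k)\in G_{r_k}\times W$ satisfy \eqref{eq:pair} with $r=r_k$ and be independent of the earlier triples. By the Stone--Weierstrass theorem, we can assign to each value of $g_k$ a function $\phi_k\in C^1(X)$ such that
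\[
0\leq\phi_k\leq1\quad\text{and}\quad\big|\phi_k-\|Dg_k\|\big|\leq\eta_k\quad\text{on }K.
\]
This completes the recursion. Note that $\E\phi_k(x)\leq3\eta_k$ for all $x\in K$.

Let $h_k=\psi_kg_k$. On $K$, the product rule gives
\[
\|Dh_k\|\leq\psi_k\|Dg_k\|+\eta_k\leq\psi_k\phi_k+2\eta_k=\psi_k-\psi_{k+1}+2\eta_k,
\]
so $\sum_k\|Dh_k\|\leq2$ there. Since $K$ is convex, for every outcome the map $x\mapsto(h_k(x)-h_k(0))_k$ is $2$-Lipschitz from $K$ to $\ell_1$. Hence $m\mapsto(\da{h_k}m)_k$ is an operator from $\F(K)$ to $\ell_1$. By the Schur property it maps $W$ to a relatively norm compact set, and so $|h_k|_W\to0$. Bounded convergence yields
\begin{equation}\label{eq:zero}
\E\da{h_k}{m_k}\to0.
\end{equation}

On the other hand, on $K$ we have
\[
\|D(g_k-h_k)\|\leq1-\psi_k+\eta_k\leq\sum_{j<k}\phi_j+\eta_k.
\]
For $j<k$, the independence of $\phi_j$ and $m_k$ gives $\E\int\phi_j\dd\sigma_{m_k}\leq3\eta_j$. By \eqref{eq:sigma},
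\[
\E|\da{g_k-h_k}{m_k}|\leq3\sum_{j\leq k}\eta_j<\ep/2.
\]
Thus $\E\da{h_k}{m_k}>\ep/2$ for every $k$, contrary to \eqref{eq:zero}.
\end{proof}

\begin{lemma}\label{lm:global}
Let $X$ be a Banach space, let $W\subseteq\F(X)$ be weakly precompact and let $\ep>0$. There are a compact set $K\subseteq X$, a Borel probability measure $\nu$ on $K$ and a constant $C$ such that, for every Lipschitz $g\in C^1(X)$,
\[
|g|_W\leq\ep\Lip(g)+C\Big(\int\|Dg\|\dd\nu+\|g\|_K\Big).
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{pr:tight} with $\ep/2$, and replace $K$ by the closed convex hull of $K\cup\{0\}$. Then $|g|_W\leq\frac\ep2\Lip(g)+|g|_{\tau(W)}$. Now apply Lemma \ref{lm:control} to $\tau(W)$ and $\ep/2$.
\end{proof}

A Lipschitz function need not be differentiable $\nu$-almost everywhere. The next lemma supplies a substitute for the derivative. It is not canonical, but it is linear, and that is what we need.

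\begin{lemma}\label{lm:gradient}
Let $X$ be a reflexive space with a monotone basis, and let $\nu$ be a Borel probability measure on a compact subset of $X$. There is a linear map $\nabla:\Lip_0(X)\to L_2(\nu;X^*)$ such that, for each $f\in\Lip_0(X)$,
\begin{enumerate}
\item there are $g_j\in C^1(X)$ with $\Lip(g_j)\leq\Lip(f)$, $g_j\to f$ pointwise, and $Dg_j\to\nabla f$ in the norm of $L_2(\nu;X^*)$;
\item $\|\nabla f(x)\|\leq\Lip(f)$ for $\nu$-almost every $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_k$, $k\geq1$, be the basis projections. Take a smooth probability density $\rho_k$ on $P_kX$, supported in the ball of radius $1/k$, and define
\begin{equation}\label{eq:smooth}
\Phi_kf(x)=\int_{P_kX}f(P_kx-v)\rho_k(v)\dd v.
\end{equation}
Then $\Phi_k$ is linear, $\Phi_kf\in C^1(X)$, $\Lip(\Phi_kf)\leq\Lip(f)$, and $\Phi_kf\to f$ pointwise. Fix a non-principal ultrafilter on the positive integers. Since $L_2(\nu;X^*)$ is reflexive, the bounded sequence $(D\Phi_kf)_k$ has a weak limit $\nabla f$ along this ultrafilter, and $\nabla f$ depends linearly on $f$. By Mazur's theorem there is $g_j\in\conv\{\Phi_kf:k\geq j\}$ with $\|Dg_j-\nabla f\|_{L_2}<1/j$. This proves (1). Passing to an almost everywhere convergent subsequence of $(Dg_j)$ gives (2).
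\end{proof}

\begin{proof}[Proof of Theorem \ref{th:transfer}]
Renorm $X$ so that its basis is monotone. Let $W\subseteq\F(X)$ be weakly precompact and let $\ep>0$. Take $K,\nu,C$ from Lemma \ref{lm:global}, and $\nabla$ from Lemma \ref{lm:gradient}. Applying Lemma \ref{lm:global} to the functions $g_j$ and letting $j\to\infty$ for each fixed $m\in W$, we get
\begin{equation}\label{eq:key}
|f|_W\leq\ep\Lip(f)+C\Big(\int\|\nabla f\|\dd\nu+\|f\|_K\Big),\qquad f\in\Lip_0(X).
\end{equation}

(1) Let $Z=L_2(\nu;X^*)\oplus_1C(K)$ and define $R:\Lip_0(X)\to Z$ by $Rf=C\cdot(\nabla f,f\res K)$. The first component has reflexive codomain and the second is compact, so $R$ and $R^*$ are weakly compact. If $m\in W$, then $|\da fm|\leq\ep\Lip(f)+\|Rf\|$ for all $f$. By the Hahn--Banach theorem,
\[
W\subseteq\ep B_{\F(X)^{**}}+R^*(B_{Z^*}).
\]
As $\ep$ was arbitrary, Grothendieck's lemma shows that $W$ is relatively weakly compact in the Banach space $\F(X)^{**}$, and therefore in its closed subspace $\F(X)$. In particular, every weakly Cauchy sequence in $\F(X)$ converges weakly.

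(2) Fix representatives of the functions $\nabla f_n$. By linearity and Lemma \ref{lm:gradient}\,(2), for $x$ outside a single $\nu$-null set we have
\[
\Big\|\sum_na_n\nabla f_n(x)\Big\|\leq\Lip\Big(\sum_na_nf_n\Big)
\]
for all finitely supported rational sequences $(a_n)$, and hence for all finitely supported real ones. For such $x$, the assignment $f_n\mapsto\nabla f_n(x)$ extends to an operator from $[f_n]$ to $X^*$. The hypothesis gives $\|\nabla f_n(x)\|\to0$, so $\int\|\nabla f_n\|\dd\nu\to0$ by bounded convergence. Also $\|f_n\|_K\to0$. By \eqref{eq:key}, $\limsup_n|f_n|_W\leq\ep\sup_n\Lip(f_n)$, and $\ep$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:lp}]
Let $X$ be reflexive. Any sequence in $\F(X)$ lies in $\F(X_0)$ for some separable closed subspace $X_0\subseteq X$. By Zippin's theorem \cite{Zi}, $X_0$ embeds isomorphically into a reflexive space $Y$ with a basis. Then $\F(X_0)$ embeds into $\F(Y)$, and the first assertion follows from Theorem \ref{th:transfer}\,(1).

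Suppose that $\ell_q\comp\F(\ell_p)$, and let $p',q'$ be the conjugate exponents. Then there are a weakly null sequence $(m_n)$ in $\F(\ell_p)$ and a sequence $(f_n)$ in $\Lip_0(\ell_p)$, equivalent to the unit vector basis of $\ell_{q'}$, with $\da{f_n}{m_n}=1$. Since $q'>p'$, every operator from $\ell_{q'}$ to $\ell_{p'}$ is compact by Pitt's theorem. This contradicts Theorem \ref{th:transfer}\,(2). Finally, $\ell_q\comp\F(\ell_q)$ by Proposition \ref{pr:lift}.
\end{proof}

\begin{remark}
Lemma \ref{lm:global} also shows that $\F(c_0)\not\cong\pel$. Otherwise $\ell_{3/2}\comp\F(c_0)$, and we obtain $(m_n)$ and $(f_n)$ as above, with $\Lip(\sum a_nf_n)\leq L\|a\|_3$ for some $L$. Define $\Phi_k$ by \eqref{eq:smooth}, using the usual basis of $c_0$. Since $\ell_1$ has cotype $2$, there is $L'$ such that $\sum_{n<N}\|D\Phi_kf_n(x)\|\leq L'N^{5/6}$ for all $N,k,x$. Apply Lemma \ref{lm:global} to $\Phi_kf_n$, with $W=\{m_n:n\in\omega\}$ and $\ep=1/(2L)$. Summing over $n<N$ and letting $k\to\infty$ gives
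\[
N\leq N/2+CL'N^{5/6}+C\sum_{n<N}\|f_n\|_K.
\]
This is false for large $N$, because $\|f_n\|_K\to0$.
\end{remark}

\section{The proof of Theorem \ref{th:main}}\label{se:main}

We begin with the invariant. List $2^{<\omega}$ as $u_0,u_1,\ldots$ in order of non-decreasing length, and put $w_{u_i}=2^{2^i}$. Then $w_\varnothing=2$, $|u|\leq w_u$, $\sum_uw_u^{-1}\leq1$, and
\begin{equation}\label{eq:lacunary}
\gamma_u:=\sum_{v\neq u}\min\Big\{\frac{w_u}{w_v},\frac{w_v}{w_u}\Big\}\to0\quad\text{as }|u|\to\infty.
\end{equation}
Let $\alpha\in2^\omega$. A sequence $(f_n)$ in a Banach space is an \emph{$\alpha$-sequence}, with constant $L>0$, if
\[
\Big\|\sum_{n\in G}\pm f_n\Big\|\leq Lw_u
\]
for all $u\prec\alpha$, all $G\subseteq\omega$ with $|G|\leq w_u^4$, and all choices of signs. Such a sequence is weakly null, since otherwise these sums would grow linearly in $|G|$ along a subsequence. Subsequences of $\alpha$-sequences, and their images under operators, are again $\alpha$-sequences.

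For a Banach space $Y$, let $\Lambda(Y)$ be the set of $\alpha\in2^\omega$ for which there are an $\alpha$-sequence in $Y^*$ and a weakly compact subset of $Y$ on which it does not tend to $0$ uniformly. Clearly
\begin{equation}\label{eq:monotone}
Y\comp Z\quad\Longrightarrow\quad\Lambda(Y)\subseteq\Lambda(Z),
\end{equation}
so $\Lambda$ is an isomorphic invariant. If $Y$ is reflexive, then $\alpha\notin\Lambda(Y)$ exactly when every $\alpha$-sequence in $Y^*$ is norm null.

\begin{lemma}\label{lm:invariant}
If $X$ is reflexive and has a basis, then $\Lambda(\F(X))=\Lambda(X)$.
\end{lemma}

\begin{proof}
We have $\Lambda(X)\subseteq\Lambda(\F(X))$ by Proposition \ref{pr:lift} and \eqref{eq:monotone}. Let $\alpha\notin\Lambda(X)$, and let $(f_n)$ be an $\alpha$-sequence in $\Lip_0(X)$. It is bounded and tends to $0$ pointwise. Its image under any operator from $[f_n]$ to $X^*$ is an $\alpha$-sequence, and is therefore norm null. Theorem \ref{th:transfer}\,(2) now shows that $\alpha\notin\Lambda(\F(X))$.
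\end{proof}

To compute $\Lambda$ we use the following observation. Let $(f_n)$ be an $\alpha$-sequence in $Y^*$ with constant $L$, and let $x_n\in Y$ satisfy $\da{f_n}{x_n}\geq c>0$. The average of $\da{\sum_G\theta_nf_n}{\sum_G\theta_nx_n}$ over all signs $\theta_n$ is at least $c|G|$. Therefore
\begin{equation}\label{eq:lower}
\max_\pm\Big\|\sum_{n\in G}\pm x_n\Big\|\geq\frac cLw_u^3\qquad\text{whenever }u\prec\alpha\text{ and }|G|=w_u^4.
\end{equation}

\begin{lemma}\label{lm:sums}
Let $Z$ be the $\ell_2$-sum of countably many reflexive spaces $Y_i$.
\begin{enumerate}
\item Let $Y$ be a closed subspace of $Z$, and let $(x_n)$ be a bounded sequence in $Y$ with $\|x_n(i)\|\to0$ for each $i$. Then $\da{f_n}{x_n}\to0$ for every $\alpha\in2^\omega$ and every $\alpha$-sequence $(f_n)$ in $Y^*$.
\item $\Lambda(Z)=\bigcup_i\Lambda(Y_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If not, then after changing signs and passing to a subsequence we have $\da{f_n}{x_n}\geq c>0$. Passing to a further subsequence, $(x_n)$ is a summable perturbation of a disjointly supported sequence in $Z$. Hence $\|\sum_G\pm x_n\|\leq C|G|^{1/2}$ for some $C$ and all finite $G$. This contradicts \eqref{eq:lower} when $u$ is long enough.

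(2) One inclusion is \eqref{eq:monotone}. Let $\alpha\notin\bigcup_i\Lambda(Y_i)$ and let $(f_n)$ be an $\alpha$-sequence in $Z^*$. Then $\|f_n(i)\|\to0$ for each $i$. Choose $x_n\in Z$ with $\|x_n(i)\|=\|f_n(i)\|$ and $\da{f_n(i)}{x_n(i)}=\|f_n(i)\|^2$. By (1), $\|f_n\|^2=\da{f_n}{x_n}\to0$.
\end{proof}

Next we construct spaces with a prescribed invariant. Let $T$ be a tree on $2\times\omega$. For $x\in c_{00}(T)$ and $u\in2^{<\omega}$, define
\begin{align*}
\|x\|_{\ch}&=\max\Big\{\|x\|_2,\ \max_{F\text{ a chain}}\sum_{t\in F}|x(t)|\Big\},\\
|x|_u&=\inf\big\{w_u^{-1}\|a\|_{\ch}+w_u\|b\|_2: a,b\in c_{00}(T),\ a+b=x\one_{T[u]}\big\},\\
\|x\|&=\Big(\sum_u|x|_u^2\Big)^{1/2}.
\end{align*}
Directly from the definitions,
\begin{equation}\label{eq:bounds}
w_u^{-1}\|x\one_{T[u]}\|_2\leq|x|_u\leq\min\big\{w_u^{-1}\|x\|_{\ch},\,w_u\|x\one_{T[u]}\|_2\big\},
\end{equation}
and hence $\frac12\|x\|_2\leq\|x\|\leq\|x\|_{\ch}$. Let $V(T)$ be the completion of $(c_{00}(T),\|\cdot\|)$. All these seminorms are monotone in $|x|$, so the unit vectors $e_t$ form a $1$-unconditional basis of $V(T)$.

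By \eqref{eq:bounds}, the completion $Y_u$ of $(c_{00}(T[u]),|\cdot|_u)$ is isomorphic to a Hilbert space. The map $x\mapsto(x\one_{T[u]})_u$ embeds $V(T)$ isometrically into the $\ell_2$-sum of the $Y_u$. Thus $V(T)$ is reflexive.

In the infimum defining $|x|_u$ we may require that $|a|,|b|\leq|x|\one_{T[u]}$. Indeed, moving $a(t)$ to the nearest point of the interval between $0$ and $(x\one_{T[u]})(t)$ increases neither $|a(t)|$ nor $|b(t)|$. It follows that $\|x\|$ does not depend on which tree containing the support of $x$ is used. It also follows that an embedding of $T$ into $T'$ induces an isometry of $V(T)$ onto a $1$-complemented subspace of $V(T')$.

\begin{lemma}\label{lm:V}
For every tree $T$ on $2\times\omega$, we have $\Lambda(V(T))=p[T]$.
\end{lemma}

\begin{proof}
Let $\alpha\in p[T]$, and let $(t_n)$ be a branch of $T^\alpha$ with $|t_n|=n$. Take $u\prec\alpha$, $|G|\leq w_u^4$ and $x\in c_{00}(T)$. If $a+b=x\one_{T[u]}$, then by the Cauchy--Schwarz inequality,
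\[
\sum_{n\in G,\ n\geq|u|}|x(t_n)|\leq\|a\|_{\ch}+w_u^2\|b\|_2.
\]
So this sum is at most $w_u|x|_u\leq w_u\|x\|$. The terms with $n<|u|$ contribute at most $2|u|\|x\|\leq2w_u\|x\|$. Hence the coordinate functionals $e_{t_n}^*$ form an $\alpha$-sequence with constant $3$. Their norms are at least $1$, so $\alpha\in\Lambda(V(T))$.

Now let $\alpha\notin p[T]$, and let $(f_n)$ be an $\alpha$-sequence in $V(T)^*$ with constant $L$. We show in two steps that $\|f_n\|\to0$.

\emph{Step 1.} We claim that
\begin{equation}\label{eq:step}
\sup\{\da{f_n}x:x\in c_{00}(T),\ \|x\|_{\ch}\leq1\}\to0.
\end{equation}
If not, then along a subsequence there are $x_n\in c_{00}(T)$ with $\|x_n\|_{\ch}\leq1$ and $\da{f_n}{x_n}\geq c>0$. We have $\da{f_n}{e_t}\to0$ for each $t$. So, by passing to a subsequence, deleting coordinates and halving $c$, we may assume that the $x_n$ have disjoint supports. Let $N_t=\{t'\in T:t\preccurlyeq t'\}$. After a further extraction, the limit
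\[
\mu(t)=\lim_n\|x_n\one_{N_t}\|_2^2\in[0,1]
\]
exists for each $t\in T$. By Fatou's lemma, $\mu(t)$ is at least the sum of $\mu$ over the immediate successors of $t$.

Let $H_k$ be the set of nodes of $T^\alpha$ of length $k$. For $t\in T^\alpha$, the sums
\[
\sum\{\mu(t'):t'\in H_k,\ t\preccurlyeq t'\},\qquad k\geq|t|,
\]
are non-increasing in $k$ and bounded by $\mu(t)$. Call their limit $\lambda(t)$. By dominated convergence, $\lambda(t)$ equals the sum of $\lambda$ over the immediate successors of $t$ in $T^\alpha$. If $\lambda(\varnothing)$ were positive, we could therefore find an infinite branch of $T^\alpha$. As $\alpha\notin p[T]$, we conclude that $\sum_{t\in H_k}\mu(t)\to0$.

Fix $0<\ep<c/(3L)$. Using \eqref{eq:lacunary}, choose $k$ so large that, with $u=\alpha\res k$,
\[
\sum_{t\in H_k}\mu(t)<\ep^2,\qquad\gamma_u<\ep,\qquad w_u^{-2}<\ep.
\]
The sets $N_t$, $t\in H_k$, partition $T[u]$, and a chain meets at most one of them. The support of each $x_n$ meets only finitely many of them. If $N$ is any finite union of them, then $\|x_n\one_N\|_2<\ep$ for all large $n$.

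We now choose a set $G$ of $w_u^4$ indices, one at a time. At each stage, let $N$ be the union of those $N_t$, $t\in H_k$, that meet the support of a vector chosen earlier. Take a new index $n$ with $\|x_n\one_N\|_2<\ep$, and put
\[
a_n=x_n\one_{T[u]\setminus N},\qquad b_n=x_n\one_N.
\]
A chain meets the support of at most one $a_n$. Since the $x_n$ are disjointly supported, for all signs we have
\[
\Big\|\sum_G\pm a_n\Big\|_{\ch}\leq w_u^2,\qquad\Big\|\sum_G\pm b_n\Big\|_2\leq\ep w_u^2.
\]
Hence $x=\sum_G\pm x_n$ satisfies $|x|_u\leq w_u+\ep w_u^3\leq2\ep w_u^3$. Also $\|x\|_{\ch}\leq w_u^4$ and $\|x\|_2\leq w_u^2$, so \eqref{eq:bounds} gives
\[
|x|_v\leq w_u^3\min\Big\{\frac{w_u}{w_v},\frac{w_v}{w_u}\Big\},\qquad v\neq u.
\]
Therefore $\|x\|\leq\sum_v|x|_v\leq3\ep w_u^3$ for all signs. This contradicts \eqref{eq:lower} and proves \eqref{eq:step}.

\emph{Step 2.} Suppose that $\|f_n\|\not\to0$. Along a subsequence there are $x_n\in c_{00}(T)$ with $\|x_n\|<1$ and $\da{f_n}{x_n}\geq c>0$. Since $|x_n|_u<1$ for every $u$, we can write $x_n\one_{T[u]}=a_{n,u}+b_{n,u}$, where
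\[
\|a_{n,u}\|_{\ch}\leq w_u,\qquad\|b_{n,u}\|_2\leq w_u^{-1},\qquad|b_{n,u}|\leq|x_n|\one_{T[u]}.
\]
For $k\geq1$, put $z_{n,k}=\sum_{|u|=k}b_{n,u}$. The sets $T[u]$, $|u|=k$, are disjoint and cover all nodes of length at least $k$. A chain of shorter nodes has at most $k$ elements, and $\|x_n\|_2\leq2$. Consequently,
\[
\|z_{n,k}\|\leq1,\qquad\|z_{n,k}\|_2\leq\sum_{|u|=k}w_u^{-1},\qquad\|x_n-z_{n,k}\|_{\ch}\leq2k+\sum_{|u|=k}w_u.
\]
The last bound does not depend on $n$. By \eqref{eq:step}, there are $n_1<n_2<\cdots$ such that $z_k=z_{n_k,k}$ satisfies $\da{f_{n_k}}{z_k}\geq c/2$. However, $\|z_k\|_2\to0$, so $|z_k|_v\to0$ for each $v$ by \eqref{eq:bounds}. This contradicts Lemma \ref{lm:sums}\,(1), applied to $V(T)$ as a subspace of the $\ell_2$-sum of the $Y_v$.
\end{proof}

The last ingredient is Bossard's construction \cite{Bos}. Renorm $\pel$ so that it has a normalised bimonotone basis $(p_n)_{n\in\omega}$. For a tree $S$ on a countable set, let $U(S)$ be the completion of $c_{00}(S)$ under
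\[
\|x\|=\sup\Big(\sum_i\Big\|\sum_{t\in I_i}x(t)p_{|t|}\Big\|^2\Big)^{1/2}.
\]
The supremum is over finite families of segments $I_i\subseteq S$ such that nodes from different segments are incomparable. A segment meets a subtree in a segment or not at all. Hence, for each subtree $S'\subseteq S$, restriction to $S'$ is a contractive projection of $U(S)$ onto an isometric copy of $U(S')$. Apart from the statement about $\Lambda$, the next lemma is due to Bossard.

\begin{lemma}\label{lm:U}
If $S$ is ill-founded, then $\pel\comp U(S)$. If $S$ is well-founded, then $U(S)$ is reflexive and $\Lambda(U(S))=\varnothing$.
\end{lemma}

\begin{proof}
An infinite branch is a subtree, and by bimonotonicity it spans an isometric copy of $\pel$. For well-founded $S$ we use induction on the rank, allowing any tail of $(p_n)$ in place of $(p_n)$. The case $S=\{\varnothing\}$ is trivial. In general, the hyperplane $\{x\in U(S):x(\varnothing)=0\}$ is the $\ell_2$-sum of the spaces built from $(p_{n+1})$ on the trees above the nodes of length one. These trees have smaller rank. So $U(S)$ is isomorphic to an $\ell_2$-sum of $\R$ and countably many reflexive spaces with empty invariant, and Lemma \ref{lm:sums}\,(2) applies.
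\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take the trees $T_y$ from Lemma \ref{lm:trees}. If $A\neq\varnothing$, fix $\alpha_0\in A$ and put $S_y=T_y^{\alpha_0}$. If $A=\varnothing$, put $S_y=\{\varnothing\}$. In both cases $S_y$ depends continuously on $y$, and is ill-founded if and only if $y\in A$. Define
\[
X_y=\ell_2\big(V(T_y)\oplus_2U(S_y)\big).
\]

We first define the codes $d_y$. The unit vectors of $X_y$ are indexed by the infinite set
\[
I_y=\omega\times\big((\{0\}\times T_y)\cup(\{1\}\times S_y)\big)\subseteq I:=\omega\times2\times(2\times\omega)^{<\omega}.
\]
Order $I$ in type $\omega$ so that $(n,i,t)$ precedes $(n,i,t')$ whenever $t\prec t'$, and list the unit vectors of $X_y$ in this order as $(e^y_l)_{l\in\omega}$. They have norm at most $1$. They form a monotone basis, because an initial segment of $I_y$ meets each copy of $S_y$ in a subtree or not at all. Let $(q^i)_{i\in\omega}$ list the finitely supported rational sequences without repetition, with $q^0=0$, and set
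\begin{equation}\label{eq:code}
d_y(i,j)=\Big\|\sum_l(q^i_l-q^j_l)e^y_l\Big\|.
\end{equation}
Then $M_{d_y}$ is isometric to $X_y$. For each $N$, the first $N$ elements of $I_y$ are locally constant in $y$, and they determine the norm on the span of the first $N$ basis vectors. Thus each $d_y(i,j)$ is locally constant in $y$, and $y\mapsto d_y$ is continuous.

Suppose that $y\in A$. Then $\pel\comp X_y$ by Lemma \ref{lm:U}, so $X_y\cong\pel$ by \eqref{eq:pel}. Hence $\F(X_y)\cong\F(\pel)\cong\pel$. Suppose instead that $y\notin A$. Then $X_y$ is reflexive, so $\F(X_y)$ is weakly sequentially complete by Theorem \ref{th:transfer}\,(1). As $\pel$ contains $c_0$, we get $\F(X_y)\not\cong\pel$. This proves (2) and (3). Moreover, Lemmas \ref{lm:invariant}--\ref{lm:U} give
\begin{equation}\label{eq:class}
\Lambda(\F(X_y))=\Lambda(X_y)=p[T_y]=[y]_E,\qquad y\notin A.
\end{equation}

It remains to prove (1). Let $y\mathrel{E}z$. The embedding of $T_y$ into $T_z$ preserves first coordinates, so it carries $S_y$ onto a subtree of $S_z$. Hence $X_y\comp X_z$, and by symmetry $X_z\comp X_y$. Since $X_y\cong\ell_2(X_y)$, we obtain $X_y\cong X_z$. This in turn implies $\F(X_y)\cong\F(X_z)$. Finally, assume that $\F(X_y)\cong\F(X_z)$. By (2), either both $y$ and $z$ belong to $A$ or neither does. In the first case $y\mathrel{E}z$ because $A$ is a class. In the second case $y\mathrel{E}z$ by \eqref{eq:class}.

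Every Polish space is Borel isomorphic to a Borel subset of $2^\omega$, and an analytic equivalence relation on such a subset extends to $2^\omega$ by adding singleton classes. Therefore $\approx$ is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:compact}]
Total boundedness is a Borel condition on $d$, so the set in question is analytic. Let $A\subseteq2^\omega$ be $\an$-complete, and let $E$ be the relation whose classes are $A$ and the singletons outside $A$. With $X_y$ and $(e_l^y)$ as in the previous proof, set
\[
Q_y=\Big\{\sum_lt_le^y_l:|t_l|\leq2^{-l}\text{ for all }l\Big\}.
\]
This is a compact convex set with dense linear span in $X_y$. Using in \eqref{eq:code} only the sequences $q$ with $|q_l|\leq2^{-l}$, we obtain codes for $Q_y$ that depend continuously on $y$.

If $y\notin A$, then $\F(Q_y)\subseteq\F(X_y)$ is weakly sequentially complete, so $\F(Q_y)\not\cong\pel$. If $y\in A$, we argue as in \cite{GP}. By Proposition \ref{pr:lift}, $\pel\cong X_y\comp\F(Q_y)$. The basis projections $P_k$ are $1$-Lipschitz retractions of $Q_y$ that converge pointwise to the identity. They induce contractive projections of $\F(Q_y)$ onto $\F(P_kQ_y)$ that converge strongly to the identity. The free space over a finite-dimensional compact convex set has the metric approximation property \cite[Corollary 1.2]{PS}, so $\F(Q_y)$ has it too. By \eqref{eq:pel}, $\F(Q_y)\cong\pel$. Thus $A$ reduces continuously to the given set.
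\end{proof}

We close with what these arguments leave open. An embedding of $T_y$ into $T_z$ need not respect the side lengths of the cubes $Q_y$ and $Q_z$, so the last proof does not reduce $E$ itself.

\begin{problem}
Is isomorphism of free spaces over compact metric spaces a complete analytic equivalence relation?
\end{problem}

Our results do not decide whether $\cls{\ell_1}$ or $\cls{L_1[0,1]}$ is Borel \cite[Problem 3.7]{Sm2}. Since the isomorphism class of $\ell_2$ among Banach spaces is Borel \cite{Bos}, the following case also seems natural.

\begin{problem}
Is $\cls{\F(\ell_2)}$ Borel?
\end{problem}

\end{document}
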